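\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{\hspace*{\parindent}Theorem}
\newtheorem{lemma}{\hspace*{\parindent}Lemma}
\newcounter{remk}
\newcommand{\rem}{\par\refstepcounter{remk}\textbf{Remark \arabic{remk}.} }

\title{Incomplete Abelian integrals and the four cusps of every conjugate locus on an ellipsoid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{center}
\parbox{12cm}{\small\textbf{Abstract.} We prove that for every $m\geq1$ the $m$-th conjugate locus of a non-umbilic point of an ellipsoid has exactly four cusps, all of them ordinary. The case $m=1$ is Jacobi's last geometric statement, proved by Itoh and Kiyohara. The general case is a conjecture going back to experiments of Sinclair. In any dimension we show that every conjugate point of multiplicity one is a fold or a cusp, provided that the principal curvatures at the initial point are distinct. We also prove the four-cusp conjecture of Bor and Tabachnikov for caustics by reflection in an ellipse. The main tool is a rearranged expansion of a sum of incomplete Abelian integrals, whose remainder has constant sign.}
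\end{center}

\bigskip

Keywords: \emph{Conjugate locus, ellipsoid, caustic, incomplete Abelian integral, Stieltjes function, elliptic billiard}

\bigskip

MSC2020: 53C22, 33E05, 37J35, 37C83.

\paragraph{1. Introduction.}

Let $p$ be a point of a closed surface of positive Gaussian curvature $\mathcal K$, and let $\gamma_\theta(s)$ be the unit speed geodesic leaving $p$ at the angle $\theta$. The $m$-th conjugate locus, or $m$-th caustic, of $p$ is the closed curve
\begin{equation}\label{eq:locus}
\Gamma_m(\theta)=\gamma_\theta(R_m(\theta)),
\end{equation}
where $R_m(\theta)$ is the $m$-th positive zero of the solution of $\xi''+\mathcal K(\gamma_\theta(s))\xi=0$, $\xi(0)=0$, $\xi'(0)=1$. The singular points of $\Gamma_m$ correspond to the critical points of $R_m$.

C.G.J.\,Jacobi asserted in his lectures \cite{Jacobi} that on an ellipsoid $\Gamma_1$ has four cusps. This assertion, known as his last geometric statement, was proved for all non-umbilic points by J.\,Itoh and K.\,Kiyohara (2004) in \cite{IK1}. They went on to study Liouville surfaces in \cite{IK2} and the first conjugate loci of higher-dimensional ellipsoids in \cite{IK3}. V.I.\,Arnold \cite{Arnold} drew attention to the higher caustics. He found at least four cusps on $\Gamma_m$ for surfaces sufficiently close to the round sphere, the required closeness depending on $m$. The numerical experiments of R.\,Sinclair (2003) in \cite{Sinclair} led to the conjecture that on an ellipsoid \emph{every} $\Gamma_m$ has \emph{exactly} four cusps (see also \cite{BT}).

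G.\,Bor and S.\,Tabachnikov \cite{BT} posed the billiard version of the problem. Light from a point inside an oval is reflected $m$ times, and the reflected rays envelop a caustic. They proved that a generic caustic of this kind has at least four cusps, and conjectured that for an ellipse there are exactly four. Together with M.\,Spivakovsky \cite{BST} they located four cusps for every ellipse and proved the conjecture for the circle. To our knowledge both conjectures have remained open.

On any surface, differentiation of the Jacobi equation gives (cf. T.\,Waters \cite{Waters})
\begin{equation}\label{eq:cubic}
\frac{dR_m}{d\theta}=-\frac{1}{\xi'(R_m)^2}\int_0^{R_m}\mathcal K_N\,\xi^3\,ds,
\end{equation}
where $\mathcal K_N$ is the derivative of $\mathcal K$ along the unit normal to the geodesic. The integrand oscillates, so the sign of (\ref{eq:cubic}) is not visible. We show that on an ellipsoid
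\begin{equation}\label{eq:square}
\frac{dR_m}{d\theta}=\frac32\,\frac{d\ln\kappa}{d\theta}\,\frac{1}{\xi'(R_m)^2}\int_0^{R_m}\xi'(s)^2\,ds,
\end{equation}
where $\kappa(\theta)$ is the normal curvature at $p$ in the direction $\theta$. This settles the first conjecture (Theorem~\ref{th:surface}). The proof works in every dimension (Theorem~\ref{th:dimn}) and for a family of Liouville metrics depending on an arbitrary Stieltjes function. A discrete counterpart of (\ref{eq:square}) settles the second conjecture (Theorem~\ref{th:billiard}).

In elliptic coordinates the conjugate points are the zeros of a sum $Z$ of incomplete Abelian integrals. An additional cusp would be a common zero of $Z$ and a second such sum $W$. These integrals diverge each time an upper limit meets a certain branch point, and the number of such meetings grows with $m$. Moreover, on the geodesics through the umbilics two branch points merge and produce a logarithmic singularity.

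D.\,Karp and S.M.\,Sitnik \cite{KS} dealt with a coalescence of the upper limit and the branch points for Legendre's integral $F(\lambda,k)$. They took an expansion valid only while the upper limit stays away from the branch points, and reversed the order of summation so that the singular terms could be summed in closed form. The result holds in the whole domain. Its remainder is a single integral of constant sign, whose kernel is the Taylor remainder of the Stieltjes function ${}_2F_1(1/2,1/2;1;-x)$. Our argument resembles this scheme. An iterated integral takes the place of their double series, and a remainder of Hermite interpolation takes the place of the Taylor remainder.

\paragraph{2. Jacobi's quadratures revisited.}

This section prepares the integrals to be rearranged. Fix $n\geq2$ and a nonconstant Stieltjes function
\begin{equation}\label{eq:sigma}
\sigma(z)=\sigma_\infty+\int_{[0,\infty)}\frac{d\mu(t)}{z+t},\qquad z>0,
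\end{equation}
where $\sigma_\infty\geq0$ and $\mu\neq0$ is a positive measure for which the integral converges. Let $a=\mathrm{diag}(a_0,\dots,a_n)$ with all $a_i>0$. The \emph{compression} of an operator to a subspace is its restriction followed by the orthogonal projection onto that subspace. For $x$ on the unit sphere $\mathbb S^n\subset\mathbb R^{n+1}$ let $B_x$ be the compression of $a$ to $x^\perp$. We equip $\mathbb S^n$ with the real analytic metric
\begin{equation}\label{eq:metric}
(w,w)=\langle\sigma(B_x)^{-1}w,w\rangle,\qquad w\in x^\perp,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the Euclidean product. The operator $B_x$ is self-adjoint for both products.

For $\sigma(z)=1/z$ the metric equals $\langle aw,w\rangle$, so $x\mapsto a^{1/2}x$ is an isometry onto the ellipsoid $\sum X_i^2/a_i=1$. The second fundamental form pulls back to a multiple of $\langle w,w\rangle$. Hence the shape operator is a multiple of $B_x^{-1}$. For every $\sigma$ we therefore call the eigenvectors of $B_x$ \emph{principal directions}, and call $x$ \emph{umbilic} if $B_x$ is scalar.

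Let $\gamma(s)$ be the geodesic with initial point $p$ and initial unit velocity $v$. Write $B=B_p$, and let $B_v$ be the compression of $B$ to the orthogonal complement of $v$ in the metric (\ref{eq:metric}). Put
\begin{gather*}
P(z)=\prod_{i=0}^n(z-a_i),\qquad U(z,s)=\det(z-B_{\gamma(s)})=\prod_{k=1}^n(z-\lambda_k(s)),\\
C(z)=\det(z-B_v)=\prod_{j=1}^{n-1}(z-c_j),\qquad Q(z)=-4P(z)C(z)\sigma(z).
\end{gather*}
A prime denotes $\partial/\partial s$ and a subscript $z$ denotes $\partial/\partial z$. Define
\begin{equation}\label{eq:K}
K(z,s)=\sigma_\infty+\int_{[0,\infty)}\frac{P(-t)C(-t)}{U(-t,s)^2}\,\frac{d\mu(t)}{z+t}.
\end{equation}
All $\lambda_k$ and $c_j$ lie between $\min a_i$ and $\max a_i$. So the first fraction in (\ref{eq:K}) lies between $1/M$ and $M$, where $M=(\max a_i/\min a_i)^{2n}$, and
\begin{equation}\label{eq:Kbounds}
K(z,s)\geq\frac{\sigma(z)}{M},\qquad 0<\frac{|\sigma_z(z)|}{M}\leq-K_z(z,s)\leq M|\sigma_z(z)|.
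\end{equation}
Let $\xi(z,s)$ be the solution of
\begin{equation}\label{eq:xi}
\xi''+K(z,s)\xi=0,\qquad \xi(z,0)=0,\quad \xi'(z,0)=1.
\end{equation}
The functions $U$, $K$ and $\xi$ are real analytic in $z>0$, in $s\in\mathbb R$ and in the \emph{data} $(a,p,v)$. By (\ref{eq:Kbounds}), $\xi(z,\cdot)$ has infinitely many positive zeros. They are simple and hence depend analytically on $z$ and the data.

We call the data \emph{generic} if the $a_i$ are distinct, all coordinates of $p$ are nonzero, and all components $v_k$ of $v$ in an orthonormal eigenbasis of $B$ are nonzero. Generic data are dense, and we assume genericity until the end of this section. The usual formula for the characteristic polynomial of a compression gives, with $x=\gamma(s)$,
\begin{equation}\label{eq:compress}
\frac{U(z,s)}{P(z)}=\sum_i\frac{x_i^2}{z-a_i},\qquad
\frac{C(z)}{U(z,0)}=\sum_k\frac{v_k^2}{z-\lambda_k(0)}.
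\end{equation}
Thus the $\lambda_k(0)$ strictly interlace the $a_i$, and the $c_j$ strictly interlace the $\lambda_k(0)$. Taking residues we find $x_i^2=U(a_i)/P_z(a_i)$ and $v_k^2=C(\lambda_k)/U_z(\lambda_k)$. So the $\lambda_k$ are coordinates near $p$, and the $c_j$ are coordinates near $v$ on the sphere of unit vectors at $p$. Logarithmic differentiation shows that
\begin{equation}\label{eq:eigen}
(a-\lambda_k)\frac{\partial x}{\partial\lambda_k}=-\frac x2,\qquad
(B-c_j)\frac{\partial v}{\partial c_j}=-\frac v2.
\end{equation}
In particular, these coordinate vectors are eigenvectors of $B_x$ and $B_v$, with eigenvalues $\lambda_k$ and $c_j$. By (\ref{eq:eigen}) and the $z$-derivative of (\ref{eq:compress}), the metric is
\begin{equation}\label{eq:stackel}
\sum_k\frac{U_z(\lambda_k)\,d\lambda_k^2}{-4P(\lambda_k)\sigma(\lambda_k)}.
\end{equation}
Jacobi's separation of variables \cite{Jacobi} applies to any metric of the form $\sum U_z(\lambda_k)d\lambda_k^2/f(\lambda_k)$. It states that along a unit speed geodesic the numbers $(U_z(\lambda_k)\lambda_k')^2/f(\lambda_k)$ are the values at $\lambda_k$ of a fixed monic polynomial of degree $n-1$. At $s=0$ we identify this polynomial as $C$. Hence, for small $s$,
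\begin{equation}\label{eq:jacobi}
y_k:=U_z(\lambda_k)\lambda_k'\quad\text{satisfies}\quad y_k^2=Q(\lambda_k)\neq0.
\end{equation}

\begin{lemma}\label{lm:kernel}
For $z>0$ and all real $s$,
\begin{equation}\label{eq:hermite}
2UU''-(U')^2+Q=-4KU^2.
\end{equation}
\end{lemma}

\rem Identity (\ref{eq:hermite}) has the form of the classical equation for a product of two solutions of a Sturm--Liouville equation. For ellipsoids the link between geodesics and such spectral problems is well known, see \cite{Knorrer,Moser}.

\textbf{Proof.} By analyticity it suffices to take $s$ small. The polynomial $N=(U')^2-2UU''$ has degree at most $2n-1$ in $z$. Differentiating $U(\lambda_k(s),s)=0$ we get $U'(\lambda_k,s)=-y_k$, so $N(\lambda_k)=Q(\lambda_k)$. Now differentiate $Q(\lambda_k)=U'(\lambda_k,s)^2$ in $s$ and divide by $\lambda_k'\neq0$. This gives
\[
Q_z=2U'U_z'-2U_zU''=N_z\qquad\text{at }z=\lambda_k.
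\]
Thus $N$ is the Hermite interpolant of $Q$ with double nodes $\lambda_1,\dots,\lambda_n$.

The interpolation remainder of the monic polynomial $PC$ of degree $2n$ is $U^2$. The remainder of $PC/(z+t)$, multiplied by $z+t$, is a polynomial of degree at most $2n$ divisible by $U^2$. Evaluating it at $z=-t$, we see that it equals $P(-t)C(-t)U(z)^2/U(-t)^2$. Integration with respect to $\mu$ yields $Q-N=-4KU^2$.~$\square$

\medskip

Fix $j$ and write $c=c_j$, $\xi(s)=\xi(c,s)$, $u(s)=U(c,s)$ and $h(s)=U_z(c,s)/u(s)$. Note that $u(0)\neq0$. For a polynomial $T(z)=T_{n-1}z^{n-1}+\dots+T_0$ we have
\begin{equation}\label{eq:partial}
\sum_k\frac{T(\lambda_k)}{(z-\lambda_k)U_z(\lambda_k)}=\frac{T(z)}{U(z)},\qquad
\sum_k\frac{T(\lambda_k)}{U_z(\lambda_k)}=T_{n-1}.
\end{equation}
Since $d\lambda_k/y_k=ds/U_z(\lambda_k)$, the two sums mentioned in the introduction can be written for small $s$ as
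\begin{align}
Z(s)&=\sum_k\int_{\lambda_k(0)}^{\lambda_k(s)}\frac{d\lambda}{(c-\lambda)\sqrt{Q(\lambda)}}=\int_0^s\frac{dt}{u(t)},\label{eq:Z}\\
W(s)&=\sum_k\int_{\lambda_k(0)}^{\lambda_k(s)}\frac{d\lambda}{(c-\lambda)^2\sqrt{Q(\lambda)}}=\int_0^s\frac{h(t)\,dt}{u(t)}.\label{eq:W}
\end{align}
In the $k$-th integral the root has the sign of $y_k$. In sections 2 and 3 a dot denotes $\partial/\partial c_j$, with $a$, $p$, $s$ and the other $c_l$ fixed.

\begin{lemma}\label{lm:variation}
\emph{a)} The equation $\alpha''+K(c,s)\alpha=0$ has a solution with $\alpha(0)=1$ such that $u=u(0)\alpha^2$ for all real $s$. For small $s$,
\begin{equation}\label{eq:Zxi}
Z=\frac{\xi}{u(0)\alpha},\qquad uZ^2=\frac{\xi^2}{u(0)}.
\end{equation}

\emph{b)} For all real $s$ the Jacobi fields $\partial\gamma/\partial c_1,\dots,\partial\gamma/\partial c_{n-1}$ are mutually orthogonal, and $(\dot\gamma,\dot\gamma)=(\dot v,\dot v)\,\xi^2$.

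\emph{c)} For small $s$,
\begin{equation}\label{eq:Zdot}
\dot Z=\tfrac12hZ-\tfrac32W.
\end{equation}
\end{lemma}

\rem The splitting of the Jacobi fields in b) is known and is basic to \cite{IK3}. We include a proof because we need the particular form (\ref{eq:xi}) of the scalar equations.

\textbf{Proof.} a) As $Q(c)=0$, identity (\ref{eq:hermite}) at $z=c$ says that $\alpha=\sqrt{u/u(0)}$ solves the equation near $s=0$. Continue this solution to the real line. The equality $u=u(0)\alpha^2$ persists by analyticity. Since $\alpha\xi'-\alpha'\xi=1$, we have $(\xi/\alpha)'=u(0)/u$, and (\ref{eq:Zxi}) follows.

b) By (\ref{eq:partial}),
\[
\sum_k\int_{\lambda_k(0)}^{\lambda_k(s)}\frac{T(\lambda)\,d\lambda}{\sqrt{Q(\lambda)}}=T_{n-1}s.
\]
Differentiate this in $c$, using $\partial_cQ^{-1/2}=-\frac12(c-\lambda)^{-1}Q^{-1/2}$ and then (\ref{eq:partial}):
\[
\sum_k\frac{T(\lambda_k)\dot\lambda_k}{y_k}=\frac12\sum_k\int_{\lambda_k(0)}^{\lambda_k(s)}\frac{T(\lambda)\,d\lambda}{(c-\lambda)\sqrt{Q(\lambda)}}=\frac12T(c)Z.
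\]
Choosing for $T$ the Lagrange basis polynomials with nodes $\lambda_k$, we find
\begin{equation}\label{eq:lambdadot}
\dot\lambda_k=\frac{y_k\,uZ}{2(c-\lambda_k)U_z(\lambda_k)}.
\end{equation}
Write $u_l$, $Z_l$ for the functions belonging to $c_l$. Then (\ref{eq:stackel}), (\ref{eq:jacobi}) and (\ref{eq:lambdadot}) give
\[
\Bigl(\frac{\partial\gamma}{\partial c_j},\frac{\partial\gamma}{\partial c_l}\Bigr)
=\frac{u_jZ_ju_lZ_l}{4}\sum_k\frac{C(\lambda_k)}{(c_j-\lambda_k)(c_l-\lambda_k)U_z(\lambda_k)}.
\]
For $l\neq j$ the sum vanishes by the second formula in (\ref{eq:partial}). For $l=j$ it equals $-C_z(c)/u$ by the first one. In view of (\ref{eq:Zxi}), $(\dot\gamma,\dot\gamma)$ is then a constant multiple of $\xi^2$. Letting $s\to0$ shows that the constant is $(\dot v,\dot v)$. Both conclusions extend to all real $s$ by analyticity.

c) Differentiate the sum in (\ref{eq:Z}). The integrands contribute $-\frac32W$. By (\ref{eq:lambdadot}), the upper limits contribute
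\[
\frac{uZ}{2}\sum_k\frac{1}{(c-\lambda_k)^2U_z(\lambda_k)}=\frac{uZ}{2}\cdot\frac{U_z(c)}{u^2}=\frac{hZ}{2}.~~~\square
\]

\paragraph{3. Expansion with a remainder of constant sign.}

The integral (\ref{eq:W}) is defined only up to the first zero of $u$. By Sturm's separation theorem, this zero comes before the first positive zero of $\xi$. We now rearrange $W$ so that all its singularities are collected in three explicit terms. Denote
\begin{equation}\label{eq:rho}
\rho(s)=-\int_0^sK_z(c,t)\,\xi(c,t)^2\,dt.
\end{equation}
This function is defined for all data and is analytic on the real line. By (\ref{eq:Kbounds}), for every $s>0$,
\begin{equation}\label{eq:rhobounds}
0<\frac{|\sigma_z(c)|}{M}\int_0^s\xi^2dt\leq\rho(s)\leq M|\sigma_z(c)|\int_0^s\xi^2dt.
\end{equation}

\begin{lemma}\label{lm:expansion}
For generic data and small $s$,
\begin{equation}\label{eq:expansion}
W=hZ-\frac{uh'}{2}Z^2-\frac{Q_z(c)}{12}Z^3+\frac{\rho}{u(0)}.
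\end{equation}
\end{lemma}

\textbf{Proof.} With $\ell=\ln|U|$, identity (\ref{eq:hermite}) reads $2\ell''+(\ell')^2+Q/U^2=-4K$. Differentiate it in $z$ at $z=c$, where $\ell_z=h$ and $Q=0$:
\[
2h''+\frac{2u'h'}{u}+\frac{Q_z(c)}{u^2}=-4K_z(c,s).
\]
Let $\mathcal D=u\,d/ds$, which is differentiation with respect to $Z$. The last equality becomes
\begin{equation}\label{eq:D2h}
\mathcal D^2h=-\tfrac12Q_z(c)-2u^2K_z(c,s).
\end{equation}
Expand $h$ in the variable $Z$ about the \emph{upper} limit of integration:
\[
h(t)=h(s)-(Z(s)-Z(t))\,\mathcal Dh(s)+\int_t^s(Z(\tau)-Z(t))\,\mathcal D^2h(\tau)\,dZ(\tau).
\]
Substitute this into $W=\int_0^sh\,dZ$ and reverse the order of the two integrations. Since $Z(0)=0$, the inner integral is
\[
\int_0^\tau(Z(\tau)-Z(t))\,dZ(t)=\tfrac12Z(\tau)^2.
\]
We obtain
\[
W=hZ-\frac12Z^2\,\mathcal Dh+\frac12\int_0^sZ^2\,\mathcal D^2h\,dZ.
\]
The first term of (\ref{eq:D2h}) contributes $-Q_z(c)Z^3/12$. The second contributes $-\int_0^sK_z\,uZ^2dt$, which is $\rho/u(0)$ by (\ref{eq:Zxi}).~$\square$

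\medskip

For $w$ orthogonal to $v$, let $Y_w$ be the Jacobi field along $\gamma$ with $Y_w(0)=0$ and $Y_w'(0)=w$. In the next theorem the data are arbitrary.

\begin{theo}\label{th:formula}
\emph{a)} For all real $s$ and all $w$ orthogonal to $v$,
\begin{equation}\label{eq:gram}
(Y_w(s),Y_w(s))=(\xi(B_v,s)^2w,w).
\end{equation}
In particular, the multiplicity of $\gamma(s)$, $s>0$, as a conjugate point of $p$ is the number of indices $j$ with $\xi(c_j,s)=0$.

\emph{b)} Let $c$ be a simple eigenvalue of $B_v$ with unit eigenvector $e$. Let $R$ be the $m$-th positive zero of $\xi(c,\cdot)$, regarded as a function of the unit vector $v$. Then its derivative in the direction $e$ is
\begin{equation}\label{eq:main}
\partial_eR=-3\,(Be,v)\,\frac{\rho(R)}{\xi'(c,R)^2},
\end{equation}
and the last fraction is a positive analytic function of $v$.
\end{theo}

\rem The theorem places no restriction on $m$. It also includes the case $c=a_i$, in which $Q$ has a double zero and the Abelian integrals degenerate. The bounds (\ref{eq:rhobounds}) are unaffected by this degeneration.

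\textbf{Proof.} Both sides of (\ref{eq:gram}) depend continuously on the data. So do both sides of (\ref{eq:main}), as long as $c$ stays simple. We may therefore assume that the data are generic. Then the vectors $\partial v/\partial c_j$ form an orthogonal eigenbasis of $B_v$, and a) is Lemma~\ref{lm:variation}b).

To prove b), define $Z$ on the whole real line by $Z=\xi/(u(0)\alpha)$. The solution $\alpha$ depends analytically on $c$, because its initial values $1$ and $u'(0)/(2u(0))$ do. For small $s$, formulas (\ref{eq:Zdot}) and (\ref{eq:expansion}) give
\begin{equation}\label{eq:global}
\dot Z=-hZ+\frac{3uh'}{4}Z^2+\frac{Q_z(c)}{8}Z^3-\frac{3\rho}{2u(0)}.
\end{equation}
After multiplication by a power of $\alpha$, every term here is analytic on the real line. Hence (\ref{eq:global}) holds wherever $\alpha\neq0$.

At $s=R$ we have $\alpha(R)\xi'(R)=1$. Thus $\alpha(R)\neq0$ and $Z(R)=0$, and only the remainder survives in (\ref{eq:global}):
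\[
\dot Z(R)=-\frac{3\rho(R)}{2u(0)},\qquad Z'(R)=\frac1{u(R)}=\frac{\xi'(R)^2}{u(0)}.
\]
Differentiation of the equation $Z(R)=0$ in $c$ yields
\[
\dot R=-\frac{\dot Z(R)}{Z'(R)}=\frac{3\rho(R)}{2\xi'(R)^2}.
\]
Finally, $e$ is a multiple of $\dot v$, and $(B\dot v,v)=-1/2$ by (\ref{eq:eigen}). Hence $e=-2(Be,v)\dot v$, which proves (\ref{eq:main}). Positivity follows from (\ref{eq:rhobounds}).~$\square$

\paragraph{4. Singularities of the conjugate loci.}

A singular point of a curve on a surface is an \emph{ordinary cusp} if the second and third derivatives of the curve are linearly independent there. We begin with surfaces.

\begin{theo}\label{th:surface}
Let $p$ be a non-umbilic point of an ellipsoid in $\mathbb R^3$ or, more generally, of $\mathbb S^2$ with a metric \emph{(\ref{eq:metric})}. For every $m\geq1$ the conjugate locus $\Gamma_m$ has exactly four singular points. They are ordinary cusps and belong to the four geodesics that leave $p$ in the principal directions. On an ellipsoid, formula \emph{(\ref{eq:square})} holds.
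\end{theo}

\rem Ellipsoids of revolution and points on the planes of symmetry are included. At an umbilic point (\ref{eq:main}) shows that every $R_m$ is constant, so that every $\Gamma_m$ is a single point.

\textbf{Proof.} Let $\lambda_1\neq\lambda_2$ be the eigenvalues of $B$. In an orthonormal eigenbasis write $v=(\cos\theta,\sin\theta)$ and $e=(-\sin\theta,\cos\theta)$. The only eigenvalue of $B_v$ is
\[
c=\lambda_1\sin^2\theta+\lambda_2\cos^2\theta,\qquad\text{and}\qquad
\frac{dc}{d\theta}=(\lambda_1-\lambda_2)\sin2\theta=-2(Be,v).
\]
By (\ref{eq:gram}) and analyticity, $Y_e=\xi(c,s)N$, where $N$ is the parallel unit normal with $N(0)=e$. So $\xi(c,\cdot)$ is the function $\xi$ of the introduction, and (\ref{eq:main}) becomes
\begin{equation}\label{eq:Rtheta}
\frac{dR_m}{d\theta}=\frac32(\lambda_1-\lambda_2)\sin2\theta\;\frac{\rho(R_m)}{\xi'(R_m)^2}.
\end{equation}
This function has exactly four zeros modulo $2\pi$, and all of them are simple.

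Put $V(\theta)=\gamma_\theta'(R_m(\theta))$. As $Y_e(R_m)=0$, we have $d\Gamma_m/d\theta=(dR_m/d\theta)V$. The singular points of $\Gamma_m$ are therefore given by the four zeros just found. The covariant derivative of $V$ along $\Gamma_m$ is $\xi'(R_m)N$. At a singular point put $r=d^2R_m/d\theta^2\neq0$. There the second covariant derivative of $\Gamma_m$ is $rV$, and the third has the normal component $2r\xi'(R_m)N\neq0$. So the cusp is ordinary.

On an ellipsoid $K(z,s)$ is proportional to $1/z$, so that $K_z=-K/z$. Integration by parts gives
\[
\rho(R_m)=\frac1c\int_0^{R_m}K\xi^2ds=\frac1c\int_0^{R_m}(\xi')^2ds.
\]
Moreover, $c=\lambda_1\lambda_2(B^{-1}v,v)$ is a constant multiple of the normal curvature $\kappa(\theta)$. Thus (\ref{eq:Rtheta}) turns into (\ref{eq:square}).~$\square$

\medskip

In higher dimensions the result is a statement about the exponential map. A map between $n$-manifolds has a \emph{fold} or a \emph{cusp} if in suitable local coordinates it takes the form
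\[
(x_1^2,x_2,\dots,x_n)\qquad\text{or}\qquad(x_1^3+x_1x_2,x_2,\dots,x_n),
\]
respectively. The set of critical values is then locally a smooth hypersurface or a cuspidal edge. We use the criteria of Whitney and Morin in the following form (see \cite{SUY}). Suppose that the Jacobian determinant $\delta$ has $d\delta\neq0$ at a singular point, and let the vector field $\eta$ span the kernel of the differential along $\{\delta=0\}$. The point is a fold if $\eta\delta\neq0$. It is a cusp if $\eta\delta=0$ and $\eta\eta\delta\neq0$.

\begin{theo}\label{th:dimn}
Let $p$ be a point of an ellipsoid in $\mathbb R^{n+1}$ at which the principal curvatures are distinct. More generally, let $p$ be a point of $\mathbb S^n$ with a metric \emph{(\ref{eq:metric})} at which $B_p$ has simple spectrum. Let $\gamma(R)$ be any conjugate point of $p$ of multiplicity one, and let $e\perp v$ be a unit vector with $Y_e(R)=0$. Then $\exp_p$ has a cusp at $Rv$ if $e$ is a principal direction, and a fold otherwise.
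\end{theo}

\rem Thus no conjugate locus of $p$, however high its order, has a swallowtail or any other singularity $A_k$ with $k\geq4$. Conjugate points of higher multiplicity, which can occur only for $n\geq3$, are not classified here. For the first conjugate locus they are described in \cite{IK3}.

\textbf{Proof.} Use polar coordinates $(s,v)$ on the tangent space at $p$. By Gauss's lemma and (\ref{eq:gram}), $\delta^2=\prod_j\xi(c_j,s)^2$. Exactly one factor vanishes at the given point, so the corresponding eigenvalue $c$ is simple. Hence $c$, its eigenvector $e$ and the zero $R$ are analytic functions of $v$ nearby. It follows that $\delta$ is the product of $s-R(v)$ and a nonvanishing analytic function, and that we may take $\eta=\partial_e$.

Put $\beta=(Be,v)$, so that
\begin{equation}\label{eq:beta}
Be=ce+\beta v.
\end{equation}
By (\ref{eq:main}), $\eta(s-R)$ is a positive multiple of $\beta$. If $e$ is not a principal direction, then $\beta\neq0$ and the point is a fold.

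Now let $\beta=0$. It remains to show that $\partial_e\beta\neq0$. The vector $w=\partial_ee$ is orthogonal to $e$. It is nonzero, because differentiation of $(e,v)=0$ gives $(w,v)=-1$. Differentiating (\ref{eq:beta}) we get
\[
(B-c)w=(\partial_ec)\,e+(\partial_e\beta)\,v.
\]
The scalar product with $e$ shows that $\partial_ec=0$. Since $B$ has simple spectrum, the kernel of $B-c$ is spanned by $e$, so $(B-c)w\neq0$. Hence $\partial_e\beta\neq0$ and the point is a cusp.~$\square$

\paragraph{5. Caustics by reflection.}

When an ellipsoid is flattened, its geodesics turn into billiard trajectories and its curvature concentrates on the rim. This suggests that the remainder (\ref{eq:rho}) should become a sum of squares, one for each reflection. We prove such a formula directly, without passing to a limit. In this way we also cover the points of the caustic that lie outside the table or at infinity.

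In this section a dot denotes $d/dt$. Consider a family of oriented lines $\langle x,\nu\rangle=q(t)$ in the plane, with direction $e=(\cos\varphi,\sin\varphi)$ and normal $\nu=(-\sin\varphi,\cos\varphi)$. Assume that $(\dot\varphi,\dot q)\neq0$. The lines have homogeneous coordinates $L=(\nu,-q)$, and their envelope is the projective curve $X=L\times\dot L\neq0$. Put
\begin{equation}\label{eq:Delta}
\Delta=-\det(L,\dot L,\ddot L)=q\dot\varphi^3+\dot\varphi\ddot q-\dot q\ddot\varphi.
\end{equation}
Since $X\times\dot X=-\Delta L$, the envelope is singular exactly at the zeros of $\Delta$. Near a simple zero, a linear change of coordinates, a rescaling and a change of parameter give $L=(1,\tau,\tau^3+\cdots)$. Then $X=(2\tau^3+\cdots,-3\tau^2+\cdots,1)$, which is an ordinary cusp.

\begin{lemma}\label{lm:jump}
Let the family be reflected in a counterclockwise oriented oval of curvature $k>0$. Let $l(t)$ be the arc length coordinate of the point of reflection, and let $\vartheta(t)\in(0,\pi)$ be the angle from the tangent to the outgoing ray. Then
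\begin{equation}\label{eq:jump}
\Delta_{\rm out}-\Delta_{\rm in}=-6\,k^{4/3}\,\dot l^{\,2}\,\frac{d}{dt}\bigl(k^{-1/3}\sin\vartheta\bigr).
\end{equation}
\end{lemma}

\textbf{Proof.} If the lines pass through a moving point $x(t)$, then $q=\langle x,\nu\rangle$. Using $\dot\nu=-\dot\varphi e$ and $\dot e=\dot\varphi\nu$, we get from (\ref{eq:Delta})
\begin{equation}\label{eq:moving}
\Delta=\dot\varphi\langle\ddot x,\nu\rangle-2\dot\varphi^2\langle\dot x,e\rangle-\ddot\varphi\langle\dot x,\nu\rangle.
\end{equation}
Take for $x$ the point of reflection. Let $\omega$ be the direction angle of the tangent at $x$, so that $\dot\omega=k\dot l$. For the outgoing ray $\varphi=\omega+\vartheta$, and
\[
\Delta_{\rm out}=(\dot\omega+\dot\vartheta)(\dot l\dot\omega\cos\vartheta-\ddot l\sin\vartheta)
-2(\dot\omega+\dot\vartheta)^2\dot l\cos\vartheta+(\ddot\omega+\ddot\vartheta)\dot l\sin\vartheta.
\]
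The same expression with $-\vartheta$ in place of $\vartheta$ is $\Delta_{\rm in}$. The difference equals
\[
2(\ddot\omega\dot l-\dot\omega\ddot l)\sin\vartheta-6\dot\omega\dot l\dot\vartheta\cos\vartheta
=2\dot l^{\,2}(\dot k\sin\vartheta-3k\dot\vartheta\cos\vartheta),
\]
which is (\ref{eq:jump}).~$\square$

\begin{theo}\label{th:billiard}
Let $O$ be a point inside an ellipse which is not a focus. For every $m\geq1$ the envelope of the rays from $O$ reflected $m$ times has exactly four singular points in the projective plane. All of them are ordinary cusps.
\end{theo}

\rem These are necessarily the four cusps located in \cite{BST}. Adding up aberrations one reflection at a time, as in the proof below, is a familiar device of geometrical optics.

\textbf{Proof.} Write the ellipse as $\langle Ax,x\rangle=1$, where $A=\mathrm{diag}(1/a_0,1/a_1)$. Its curvature is $k=\det A/|Ax|^3$. Hence at a point of reflection
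\[
J:=k^{-1/3}\sin\vartheta=(\det A)^{-1/3}|\langle Ax,e\rangle|.
\]
The expression $\langle Ax,e\rangle^2+\langle Ae,e\rangle(1-\langle Ax,x\rangle)$ is constant along a line with direction $e$, and on the ellipse it is unchanged by reflection. So $J$, which is Joachimsthal's integral, has the same value at all reflections of a given ray. For the initial direction $e=(\cos t,\sin t)$,
\begin{equation}\label{eq:J}
(\det A)^{2/3}J^2=\langle AO,e\rangle^2+\langle Ae,e\rangle(1-\langle AO,O\rangle).
\end{equation}
This is a positive definite quadratic form in $e$. For $O=(x_0,x_1)$ its matrix is
\[
\frac1{a_0a_1}\begin{pmatrix}a_1-x_1^2&x_0x_1\\ x_0x_1&a_0-x_0^2\end{pmatrix},
\]
which is scalar only when $O$ is a focus. Therefore $\dot J$ has exactly four zeros modulo $2\pi$, all simple.

Reflection is a local diffeomorphism of the space of lines crossing the ellipse, so the condition $(\dot\varphi,\dot q)\neq0$ is preserved. For the initial pencil $\Delta=0$ by (\ref{eq:moving}). Summing (\ref{eq:jump}) over the $m$ reflections, we obtain
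\begin{equation}\label{eq:sum}
\Delta_m=-6\,\dot J\,\sum_{i=1}^mk_i^{4/3}\,\dot l_i^{\,2}.
\end{equation}
As $O$ is an interior point, $\dot l_1\neq0$ and the sum is positive. Hence $\Delta_m$ has exactly four zeros, all simple.~$\square$

\paragraph{6. Explicit computations.}

We compare (\ref{eq:square}) and (\ref{eq:sum}) with two cases that can be computed independently.

Take first the spheroid with semiaxes $1,1,b$, a point $p$ on its equator, and measure $\theta$ from the equator. Then $\kappa=\cos^2\theta+b^{-2}\sin^2\theta$. For $\theta=0$ we have $\xi=b\sin(s/b)$ and $R_m=m\pi b$, and (\ref{eq:square}) gives
\[
\frac{d^2R_m}{d\theta^2}\Big|_{\theta=0}=3(b^{-2}-1)\,\frac{m\pi b}{2}=\frac{3m\pi(1-b^2)}{2b}.
\]
On the other hand, at the signed distance $r$ from the equator $\mathcal K=b^{-2}-2(1-b^2)b^{-6}r^2+O(r^4)$, and along the geodesic $r=\theta b\sin(s/b)+O(\theta^3)$. So (\ref{eq:cubic}) gives the same value:
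\[
\frac{4(1-b^2)}{b^2}\int_0^{m\pi b}\sin^4\frac sb\,ds=\frac{3m\pi(1-b^2)}{2b}.
\]

Take next the billiard in the unit circle. After $m$ reflections $\varphi=t+2m\vartheta$ and $q=-\cos\vartheta$. As $q$ is the same as for the initial pencil, $\ddot q=-q$. Substitution into (\ref{eq:Delta}) yields
\[
\Delta_m=-6m\,\dot\vartheta\cos\vartheta\,\Bigl(1+2m\dot\vartheta+\frac{4m^2-1}{3}\dot\vartheta^2\Bigr).
\]
This agrees with (\ref{eq:sum}), in which now $J=\sin\vartheta$ and $\dot l_i=1+(2i-1)\dot\vartheta$.

\end{document}
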